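\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\pr}{\partial}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\begin{document}

\begin{abstract}
We prove that every closed connected two-sided stable minimal surface embedded in a $3$-manifold is, for every $k\geq2$, the multiplicity $k$ limit of an immortal mean curvature flow of smooth embedded connected surfaces. In higher dimensions we prove the same for strictly stable minimal hypersurfaces and for slices of products. No symmetry is assumed.
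\end{abstract}

\title{Mean curvature flow with arbitrary multiplicity convergence in manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Mean curvature flow decreases area, so a flow that survives for all time in a closed manifold is expected to settle at a minimal hypersurface. For surfaces, Mramor and Sun \cite{MS} proved a subsequential form of this statement, in which the limit carries an integer multiplicity. To use the flow in geometry and topology, one would like to know which multiplicities occur, and at which minimal hypersurfaces.

At a finite time singularity of closed embedded surfaces in $\R^3$ the multiplicity is $1$. This is a theorem of Bamler and Kleiner \cite{BK}; see also \cite{SWX}. Chen and Sun discovered that infinite time is different. They found connected flows converging with multiplicity $2$ to a plane in $\R^3$ \cite{CS1}, and to $S^n\times\{0\}$ in $S^n\times[-1,1]$ \cite{CS2}. Both constructions rely on rotational and reflection symmetry. We are not aware of an earlier connected embedded example with multiplicity at least $3$, or of one that converges to a two-sided hypersurface with higher multiplicity and has no symmetry.

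In this paper we obtain every multiplicity, in general ambient manifolds.

\begin{theorem}\label{main}
Let $\Sigma^n$ be a closed connected embedded two-sided minimal hypersurface in a Riemannian manifold $N^{n+1}$. Assume one of the following:
\begin{enumerate}
\item[(I)] $n=2$ and $\Sigma$ is stable;
\item[(II)] $n\geq3$ and $\Sigma$ is strictly stable;
\item[(III)] $n\geq3$ and $\Sigma$ has a neighborhood isometric to a product $\Sigma\times(-y_0,y_0)$.
\end{enumerate}
Then for every $k\geq2$ there is a smooth mean curvature flow $(M(t))_{t\geq0}$ of closed connected embedded hypersurfaces that converges to $k\Sigma$, as varifolds, when $t\to\infty$.

Away from $k-1$ possibly moving balls in $\Sigma$ whose radii tend to $0$, $M(t)$ consists of $k$ disjoint graphs that tend to $0$ in $C^1$. In cases \textup{(I)} and \textup{(III)} the graphs tend to $0$ smoothly at any fixed distance from these balls.
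\end{theorem}

The proof also gives the rate of the infinite time singularity. Let $\lambda\geq0$ be the first eigenvalue of the stability operator. In case (I), $\log\max|A|\asymp\sqrt t$ if $\lambda=0$, and $\log\max|A|\sim\lambda t$ if $\lambda>0$. In case (II), $\max|A|\asymp e^{\lambda t}$. In case (III), $\max|A|\asymp t^{1/(n-2)}$.

In the setting of \cite{CS2} we get the following.

\begin{coro}\label{sphere}
For all $n\geq2$ and $k\geq2$ there is an immortal flow of smooth embedded rotationally symmetric $n$-spheres in $S^n\times[-1,1]$ that converges to $S^n\times\{0\}$ with multiplicity $k$, smoothly away from the two poles.
\end{coro}

In min-max theory, higher multiplicity occurs for special metrics \cite{WZ} but not for generic ones \cite{Zhou}. For the flow, perturbing the metric does not remove it. Indeed, minimizing area in a homology class gives a smooth two-sided stable hypersurface when $n\leq 6$, and for a bumpy metric \cite{White} it is strictly stable. Hence we obtain:

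\begin{coro}
Let $N^{n+1}$ be closed and oriented, with $H_n(N;\mathbb Z)\neq0$. For every metric if $n=2$, and for every bumpy metric if $3\leq n\leq6$, connected embedded immortal flows in $N$ converge with every multiplicity $k\geq2$.
\end{coro}

Chen and Sun conjectured that a higher multiplicity limit must be stable \cite[Conjecture 1.3]{CS2}. Theorem \ref{main} shows that, for two-sided surfaces in $3$-manifolds, no condition stronger than stability can be necessary. We do not prove their conjecture. For $n\geq3$ we also leave open the degenerate stable hypersurfaces not covered by (III).

Let us describe the proof. We stack $k$ graphs over $\Sigma$ and join consecutive ones by small catenoids. Each catenoid has one unstable direction, and the mean height of the stack is one more parameter. A degree argument selects these $k$ parameters. The main work is to show that the configuration cannot break down in any other way. For this we compare the area near a neck at a given time with its value at an earlier time when the flow is almost minimal. A calibration writes this area as the sum of three terms: one that hardly changes, one that is coercive modulo the unstable direction, and a positive interaction between consecutive necks. Monotonicity of area then controls the shape of the necks and keeps them apart. When $n=2$ the interaction is logarithmic, and the comparison is made twice, at two different scales.

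Several ideas are borrowed. Selecting a threshold between pinching and opening necks comes from \cite{CS1,CS2}, and its version with several parameters is Wa\.zewski's method. Sheets joined by catenoids, with matching and balancing conditions, are familiar from the doubling construction of Kapouleas and Yang \cite{KY}. Flows driven by slowly changing necks were built by gluing in \cite{BrK,STW}, for Ricci flow and Lagrangian mean curvature flow. The dynamical instability of the catenoid was studied in \cite{MP}. Our local area inequality is of the type introduced by Brakke \cite{Brakke}.

\section{Preliminary}

\subsection{Fermi coordinates}
Near $\Sigma$ we write points as $(x,y)$ and the metric as $dy^2+\gamma_y$. Functions on $\Sigma$ are extended independently of $y$, and $B_R(x)$ denotes a ball in $\Sigma$. Let $\cL=\Delta_\Sigma+V$ be the Jacobi operator. Let $0\leq\lambda<\lambda_2$ be the first two eigenvalues of $-\cL$, and let $\phi>0$ be the first eigenfunction, with $\int\phi^2=1$.

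For a hypersurface $M$ with unit normal $\nu$, put $\nu_y=\langle\nu,\pr_y\rangle$, $\vartheta=|\nabla^My|$ and $W=\int_MH^2$. The area element of $\gamma_y$ is $1+O(y^2)$ times that of $\Sigma$, and $\Delta_Ny=-Vy+O(y^2)$. So along a mean curvature flow
\begin{equation}\label{yeq}
\pr_ty=\langle\vec H,\pr_y\rangle=\Delta_My+Vy+O(y^2+\vartheta^2).
\end{equation}
In case (III) the last two terms vanish. Multiply the second equality by $\omega^2(y-c)$ and integrate. For small $|y|$ and $|c|$ this gives, up to boundary terms,
\begin{equation}\label{cacc}
\int\omega^2\vartheta^2\leq C\int\Big(\omega^2|H||y-c|+|\nabla\omega|^2(y-c)^2+\omega^2|y||y-c|\Big).
\end{equation}
Since $\Sigma$ is itself a solution, a graphical flow $y=u(x,t)$ of bounded slope satisfies a homogeneous equation
\begin{equation}\label{graph}
u_t=\mathsf a\cdot\nabla^2u+\mathsf b\cdot\nabla u+\mathsf cu,\qquad|\mathsf a-\gamma_0^{-1}|\leq C(|u|+|\nabla u|^2),\quad|\mathsf b|+|\mathsf c|\leq C.
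\end{equation}
Standard interior, $W^{2,1}_p$ and maximum principle estimates for such equations \cite{Lieb} are used freely.

\subsection{The catenoid}
Let $h(\rho)=\int_1^\rho(s^{2n-2}-1)^{-1/2}ds$. Put $\cC=\{|y|=h(|x|)\}\subset\R^{n+1}$, $\cC_\rho=\cC\cap\{|x|\leq\rho\}$ and $\sigma=|S^{n-1}|$. We use the following theorem of Schoen \cite{Schoen}: \emph{a complete connected minimal hypersurface in $\R^{n+1}$ with exactly two ends, each a graph of bounded slope over the complement of a compact set, is a catenoid.}

The operator $L=\Delta_\cC+|A|^2$ has a positive ground state, $L\zeta_0=\mu\zeta_0$ with $\mu>0$. It decays exponentially and has the symmetries of $\cC$. For a large constant $K$, let $\zeta$ be $\zeta_0$ cut off radially between $|x|=K/2$ and $|x|=K$. Fix a field $\bn$ along $\cC$ with the same symmetries, such that $\bn\cdot\nu=1$ and $\bn$ is vertical for $|x|\geq3$. For a function $\psi$ on $\cC_{2K}$ define
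\[
\|\psi\|^2=\int_{\cC_{2K}}|\nabla\psi|^2+|A|^2\psi^2,\qquad
\cG(\psi)=\operatorname{Area}(\text{graph of }\psi\bn)-\sigma(\bar u^+-\bar u^-).
\]
Here $\bar u^\pm$ are the mean heights of the upper and lower boundary spheres of the graph. The next lemma is proved in Appendix \ref{appA}.

\begin{lem}\label{coercive}
There are $c_0,C_0>0$, depending only on $n$, such that the following holds if $K$ is large and $\e=\e(K)$ is small. If $\|\psi\|_{C^2}\leq\e$ and $\int\psi\zeta\nu=0$, then
\[
\cG(\psi)-\cG(0)\geq c_0\|\psi\|^2-C_0\Big(\int\psi\zeta\Big)^2,\qquad\Big|\int\psi(L\zeta-\mu\zeta)\Big|\leq e^{-c_0K}\|\psi\|.
\]
Moreover $\cG(s\zeta)\leq\cG(0)$ for small $s$.
\end{lem}

For $b>0$ and $p\in\R^n$ let $Z=b^{n-1}(x-p)/|x-p|^n$, and for any vector $Y$ write $\tilde Y=Y/\sqrt{1-|Y|^2}$. The field $Z$ is divergence free away from $p$, and $\tilde Z$ is the gradient of the upper half of the catenoid with center $p$ and radius $b$.

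Consider a graph with small gradient $Y$ and a horizontal field $\chi e$, with $e$ constant. Up to quartic terms, the first variation of area is
$\mathcal F(Y)=\int\frac12|Y|^2\pr_e\chi-(Y\cdot e)(Y\cdot\nabla\chi)$.
Let $Z'$ have another pole $p'$. Let $\chi$ have compact support, equal $1$ near $p$ and vanish near $p'$. The divergence theorem gives
\begin{equation}\label{force}
\mathcal F(-Z)=0,\qquad\mathcal F(Z-Z')=-\sigma b^{n-1}Z'(p)\cdot e.
\end{equation}
The last quantity is nonzero for $e=p-p'$.

\subsection{Admissible flows}
We consider hypersurfaces $M$ for which $\{\nu_y=0\}$ consists of $k-1$ \textbf{waists} $\Gamma_j$. They cut $M$ into \textbf{sheets} $S_1,\dots,S_k$ with $\pr S_i=\Gamma_{i-1}\cup\Gamma_i$. Objects attached to the nonexistent necks $0$ and $k$ are omitted or set to zero. Define
\[
a_i=\int_{S_i}y\phi,\qquad g_j=a_{j+1}-a_j,\qquad g=a_k-a_1,\qquad\theta=\frac1{kg}\sum_ia_i.
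\]
Put $\ell=\log(1/g)$ if $n=2$, and $\ell=h(\infty)$ if $n\geq3$. Set $r=g/\ell$. To a center $z_j=(p_j,c_j)$ we attach the radius
\[
r_j=g_j\phi(p_j)/2\ell
\]
and the coordinates $(x,y)\mapsto(\exp_{p_j}(r_jx),c_j+r_jy)$. Let $d_j=\dist(p_j,p_{j+1})$ and $d=\min d_j$.

\begin{definition}
A flow is \textbf{admissible} on $[0,t]$ if the following hold at all times in this interval.
\begin{enumerate}
\item[(A1)] In the coordinates attached to $z_j$, the $j$th neck is the graph of $\psi_j\bn$ over $\cC_{4K}$, with $\|\psi_j\|_{C^2}\leq\e$ and $\int\psi_j\zeta\nu=0$. The sheet $S_i$, outside the parts over $\cC_K$, is the graph of a function $u_i$ over $\Sigma\setminus\bigcup_{j=i-1,i}B_{Kr_j}(p_j)$, and $|\nabla u_i|\leq2h'(K)$.
\item[(A2)] $d\geq g^{1/2}$ if $n=2$, and $d\geq Dr$ if $n\geq3$.
\item[(A3)] $g_j\geq\delta g$, $|y|\leq\Lambda g$ and $|A|\leq n/\min r_j$.
\item[(A4)] $\frac12e^{-(\lambda+\varkappa)(s_2-s_1)}\leq g(s_2)/g(s_1)\leq2e^{-\lambda(s_2-s_1)}$ for $s_1\leq s_2$.
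\item[(A5)] $|\theta|\leq1$ and $|\xi|\leq\eta$, where $\xi_j=\int\psi_j\zeta$.
\end{enumerate}
\end{definition}

The matrix $\int\zeta\,\nu\otimes\nu$ is invertible. So, by the implicit function theorem, the orthogonality condition determines $z_j$ locally, and $z_j$ depends smoothly on $M$.

The constants are chosen in the order $\delta,\Lambda,K,\e,\varkappa,D,\eta,g_0$, where $g_0$ is the initial size of the stack. We take $\varkappa<\min(1,\lambda_2-\lambda)$. Constants $c,C$ never depend on $D,\eta,g_0$. The symbol $o(1)$ refers to $g_0\to0$, uniformly in the flow and in time. Such statements are proved along arbitrary sequences of flows and times, passing to subsequences when needed. A parameter tends to infinity \textbf{slowly} if it is chosen by a diagonal argument, so that finitely many given $o(1)$ statements remain true. Time intervals are always intersected with $[0,\infty)$.

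Let $\hat u_i$ be the function on $\Sigma$ obtained by interpolating between $u_i$ and $c_j$ in the annuli $Kr_j\leq\dist(\cdot,p_j)\leq2Kr_j$ and putting it equal to $c_j$ inside, for $j=i-1,i$. The \textbf{flux} of the $j$th neck is
\[
F_j=\int_{\Gamma_j}\pr_{\mathsf n}y=\sigma r_j^{n-1}(1+O(\e)+o(1)),
\]
where $\mathsf n$ is the upward conormal.

\section{Main result}

\subsection{A family of initial hypersurfaces}
The parameter space is $\mathcal P=\{s=(s',s_k)\in\R^{k-1}\times\R:|s'|\leq\frac34,\ |s_k|\leq\frac34\}$. Fix two distinct points of $\Sigma$, and let $p_1,p_2,\dots$ alternate between them. Put $\mathring a_i=g_0\big(s_k+\frac{i-(k+1)/2}{k-1}\big)$. Define small numbers $b_j$ by
\[
2b_jh_j=(\mathring a_{j+1}-\mathring a_j)\phi(p_j),\qquad h_j=\log(2/b_j)\ \ (n=2),\qquad h_j=h(\infty)\ \ (n\geq3).
\]
Let $\rho_j=\dist(\cdot,p_j)$, and let $\chi_*$ be a cutoff at a small fixed radius. Let $\tilde\phi$ be $\phi$, modified in $B_{6Kb_j}(p_j)$ so that it equals $\phi(p_j)$ on $B_{5Kb_j}(p_j)$. Set
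\[
u_i=\mathring a_i\tilde\phi+\Psi_{i-1}-\Psi_i,\qquad\Psi_j=\chi_*(\rho_j)\,b_j\big(h(\rho_j/b_j)-h_j\big)\leq0.
\]
The graphs of $u_j$ and $u_{j+1}$ join along $\rho_j=b_j$ to form an exact catenoid in normal coordinates. The resulting hypersurface is connected. It is also embedded. Indeed, $u_{j+1}-u_j>0$ outside the support of $\Psi_j$. On that support,
$u_{j+1}-u_j\geq2b_jh(\rho_j/b_j)-Cg_0\rho_j1_{\{\rho_j\geq5Kb_j\}}$,
which is positive for $\rho_j>b_j$ if the cutoff radius is small.

Finally, replace the $j$th catenoid by the graph of $\eta s_j\zeta\bn/\int\zeta^2$, scaled by $b_j$. Call the result $M_s(0)$ and its flow $M_s(t)$.

We have $a_i=\mathring a_i+o(g_0)$ and $b_j=(1+o(1))r_j$. So (A1)--(A5) hold strictly at $t=0$, and
\begin{equation}\label{theta0}
\Theta:=(\xi/\eta,\theta)=s+o(1)\qquad\text{at }t=0.
\end{equation}
Direct inspection also gives, at $t=0$,
\begin{equation}\label{init}
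|\hat u_i-\mathring a_i\phi|\leq C\sum_j\frac{r^{n-1}}{(r+\rho_j)^{n-2}}\ \ (n\geq3),\qquad\|\cL(\hat u_i-\mathring a_i\phi)\|_{L^1}\leq Cr^{n-1}.
\end{equation}

From now on $M(t)$ is one of these flows, on an interval where it is admissible. By (A3), (A4) and the form of the initial data, $|\nabla^mA|\leq C_mr^{-1-m}$ for all $m$. In particular, rescalings by $1/r$ subconverge smoothly.

\subsection{The motion of the sheets}

\begin{lem}\label{energy}
Put $\mathcal E=r^n$ in case \textup{(III)} and $\mathcal E=g^2$ otherwise. Then
\[
\int_M\vartheta^2\leq C\mathcal E,\qquad\int_{t-1}^tW\leq C\mathcal E,\qquad W\leq C\ell^2.
\]
\end{lem}

\begin{proof}
Let $E=|M|-k|\Sigma|$. Projecting to $\Sigma$ gives $E=\int(1-|\nu_y|)+O(\mathcal E)$, and $\frac12\vartheta^2\leq1-|\nu_y|\leq\vartheta^2$.

By \eqref{cacc} with $\omega=1$ and $c=0$, we have $\int\vartheta^2\leq Cg\sqrt W+Cg^2$. Hence $E'=-W\leq-(2\lambda+3)E+Cg^2$.

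In case (III), apply \eqref{cacc} on each $S_i$, with $c$ the mean of $\hat u_i$. The boundary terms are $O(r^n)$. The Poincar\'e inequality for $\hat u_i$ gives $\int\vartheta^2\leq CW+Cr^n$, so $E'\leq-cE+Cr^n$. We require $n\varkappa<c$.

In every case $E(0)\leq C\mathcal E$, so integration and (A4) give $E\leq C\mathcal E$. This proves the first two bounds. The third follows from the second, from $W'\leq Cr^{-2}W$ and from $W(0)\leq C$.
\end{proof}

\begin{lem}\label{test}
For a smooth function $\varphi(x,t)$,
\[
\frac d{dt}\int_{S_i}y\varphi=\int_{S_i}y(\pr_t\varphi+\cL\varphi)+F_i\varphi(p_i)-F_{i-1}\varphi(p_{i-1})+O(\|\varphi\|_{C^2(\Sigma)}\err),
\]
where $\err\leq Cg\ell^2$ and $\int_{t-1}^t\err\leq Cg^{3/2}$. In case \textup{(III)} with $\varphi$ constant, $\int_{t-1}^t\err\leq Cr^{n-1/2}$.
\end{lem}

\begin{proof}
Use \eqref{yeq} and Green's formula on $S_i$, together with
\[
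|\langle\vec H,\nabla\varphi\rangle|\leq|H|\vartheta|\nabla\varphi|,\qquad\Delta_M\varphi=\Delta_\Sigma\varphi+O\big(\|\varphi\|_{C^2}(|y|+\vartheta+|H|\vartheta)\big).
\]
By Lemma \ref{energy}, the interior errors, including $\int y\varphi H^2$, are at most $C\|\varphi\|_{C^2}(g^2+gW)$. The boundary terms in Green's formula are the flux terms, up to $Cg^2\|\varphi\|_{C^1}$.

The waist moves inside $M$ with speed at most $Cr(|\nabla H|+|H|)$, since $|\nabla\nu_y|\geq c/r$ there. By interpolation with the higher derivative bounds, this speed is at most $Cr^{-1}(r^{2-n}W)^{1/4}$. So we may take
\[
\err=g^2+gW+gr^{n-2}(r^{2-n}W)^{1/4}.
\]
In case (III) with $\varphi$ constant, the term $g^2$ is absent. Now apply Lemma \ref{energy}.
\end{proof}

In particular $|\dot a_i|\leq Cg\ell^2$. Differentiating the orthogonality condition in (A1) then gives
\begin{equation}\label{speed}
|\dot r_j|\leq Cr(\ell^2+|\dot p_j|),\qquad|\dot z_j|\leq Cr^{-n/2}\|H\|_{L^2(\text{neck }j)}+Cr\ell^2\leq C/r.
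\end{equation}
In cases (I) and (III), Lemma \ref{energy} turns this into
\begin{equation}\label{holder}
\dist(p_j(s),p_j(t))\leq C\ell\sqrt{t-s}\qquad(0\leq t-s\leq1).
\end{equation}

\begin{prop}\label{slow}
For suitable $\delta$, the inequalities $g_j\geq\delta g$ and \textup{(A4)} are strict. If $|\theta|\geq\frac12$ at some time, then $\theta\neq0$ at all later admissible times.
\end{prop}

\begin{proof}
Put $f_j=F_j\phi(p_j)$. Lemma \ref{test} with $\varphi=\phi$ gives
\begin{equation}\label{ode}
\dot a_i=-\lambda a_i+f_i-f_{i-1}+O(\err).
\end{equation}
In case (II), $g\leq Cg_0e^{-\lambda t}$ by (A4). So $e^{\lambda t}a_i(t)=a_i(0)+O(g_0^{3/2})$, and all the claims follow.

In cases (I) and (III), the error integrates to $o(r^{n-1})$ over unit time. Put $\varrho_j=g_j/g$ and use the slow time $d\tau=r^{n-1}g^{-1}dt$. Note that $r^{n-1}/g=o(1)$. We have $f_j\asymp(r\varrho_j)^{n-1}$, with constants independent of $\delta$. Let $m=r^{1-n}(f_1+f_{k-1})$. Up to errors whose integrals over $\tau$-intervals of length at most one are $o(1)$, \eqref{ode} gives
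\[
\frac d{d\tau}\log(e^{\lambda t}g)=-m,\qquad\frac{d\theta}{d\tau}=m\theta,\qquad\frac{d\varrho_j}{d\tau}\geq-C\varrho_j+c(\varrho_{j-1}^{n-1}+\varrho_{j+1}^{n-1}).
\]
Here $c,C$ depend only on $n$ and $\phi$. By (A3), $m$ lies between two positive constants. So the first equation improves (A4), and the second proves the claim about $\theta$.

At each time some $\varrho_j$ is at least $1/k$. The third inequality passes a positive lower bound from each index to its neighbors. So one unit of $\tau$ later, all $\varrho_j$ exceed a constant that depends only on $n,k,\phi$. For $\tau\leq1$ the same follows from $\varrho_j(0)=\frac1{k-1}+o(1)$. Take $\delta$ smaller than these constants.
\end{proof}

Fix $\kappa_0\in(0,\frac12)$ with $(1+\kappa_0)(\lambda+\varkappa)<\lambda_2$, and put $\kappa_1=\kappa_0/10$. When $n=2$, we say that a function $f$ on $\Sigma$ has \textbf{property (B)} if, for each $R\in[g^{\kappa_1},1]$, we can write $f=f^\flat+f^\sharp$ with
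\[
\|f^\sharp\|_{L^2}\leq CrR,\qquad|\nabla f^\flat|\leq Cr/R,\qquad|f^\flat|+\|\nabla f^\flat\|_{L^2}\leq Cr\log(2/R).
\]
Examples are $r\chi_*(\rho_j)\log\rho_j$ (truncate at $\rho_j=R$) and any $f$ with $\|f\|_{H^1}\leq Cr$ (mollify).

\begin{lem}\label{height}
The function $v_i=\hat u_i-a_i\phi$ satisfies $\|v_i\|_{L^2}=o(g)$, and it has property \textup{(B)} if $n=2$. For suitable $\Lambda$, the inequality $|y|\leq\Lambda g$ is strict.
\end{lem}

\begin{proof}
Let $P_\tau$ be $e^{\tau\cL}$ composed with the projection onto $\phi^\perp$. The measure $\varphi\mapsto\int_{S_i}y\varphi$ differs from $\hat u_i\,dx$ by $O(g^3)$ in total variation. In particular $\int v_i\phi=O(g^3)$. Apply Lemma \ref{test} to the kernel of $P_{\tau+t-s}$. By (A4) and the choice of $\kappa_0$, for $\tau\leq1$,
\[
P_\tau v_i(t)=\int_{-\infty}^tP_{\tau+t-s}\,m_s\,ds+O(\tau^{-n}g^{1+\kappa_0}).
\]
Here $m_s=F_i\delta_{p_i}-F_{i-1}\delta_{p_{i-1}}$ for $s>0$, and $m_s=-\cL(\hat u_i(0)-\mathring a_i\phi)$ for $s<0$. By \eqref{init}, $m_s$ has mass at most $Cr(\max(s,0))^{n-1}$. Hence $\|P_\tau v_i\|_{L^2}=o(g)$ for each fixed $\tau$. Lemma \ref{energy} gives $\|v_i\|_{H^1}\leq Cg$, so $\|v_i-P_\tau v_i\|_{L^2}\leq C\sqrt\tau g+Cg^3$. This proves the first claim.

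Let $n=2$. For $\tau'\leq\tau\leq1$,
\[
\|(P_{\tau'+s}-P_{\tau+s})\delta_p\|_{L^2}\leq Ce^{-\lambda_2s}\min(s^{-1/2},\tau s^{-3/2})\quad(s\leq1),
\]
and the same norm is at most $C\tau e^{-\lambda_2s}$ for $s\geq1$. Integrating, and taking $\tau'=g^{\kappa_0/3}$, gives
\[
\|v_i-P_\tau v_i\|_{L^2}\leq Cr\sqrt\tau\quad(g^{2\kappa_1}\leq\tau\leq1),\qquad\|v_i\|_{L^2}\leq Cr.
\]
Thus $(P_\tau-P_{2\tau})v_i=P_\tau(v_i-P_\tau v_i)$ is $O(r)$ in $L^\infty$ and in $H^1$, and its gradient is $O(r/\sqrt\tau)$ pointwise. Summing over dyadic $\tau\geq R^2$ proves (B), with $f^\flat=P_{R^2}v_i$.

Finally, $|a_i|\leq2g$ by (A5). So the first claim gives $\int_My^2\leq Cg^2$ with $C$ independent of $\Lambda$. By \eqref{yeq}, $(\pr_t-\Delta_M)y^2\leq Cy^2$. For $t\geq1$, the mean value inequality for subsolutions along the flow gives $\sup y^2\leq C\int_{t-1}^t\int_My^2$. (See \cite[Chapter 4]{Ecker}; the proof applies after embedding $N$ isometrically.) For $t\leq1$ we use the maximum principle. Hence $|y|\leq Cg$ with $C$ independent of $\Lambda$.
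\end{proof}

For $n\geq3$, the substitute for (B) is the next lemma, proved in Appendix \ref{appB}.

\begin{lem}\label{Lq}
Let $n\geq3$, $q=\frac{2n-1}{n-2}$, $x_0\in\Sigma$ and $\bar c_i=a_i(t)\phi(x_0)$. Rescale so that $r(t)=1$. If $R\to\infty$ slowly, then $\|\hat u_i-\bar c_i\|_{L^q(B_R(x_0))}\leq C$ at all times in $[t-R^2,t]$.
\end{lem}

By H\"older's inequality, every ball $B_\rho\subset B_R(x_0)$ then satisfies
\begin{equation}\label{L2}
\|\hat u_i-\bar c_i\|_{L^2(B_\rho)}\leq C\rho^{1-\kappa},\qquad\kappa=\tfrac{n-2}{2(2n-1)}>0.
\end{equation}

\subsection{Localized area}
Fix a point $x_0$, a radius $R$ and times $t_1\leq t$ with $T=t-t_1\leq R^2$. Assume that $g^{\kappa_1}\leq R\leq\ell^{-3}$ if $n=2$, and that $R/r\to\infty$ slowly if $n\geq3$. We call consecutive necks $j_0,\dots,j_1$ a \textbf{cluster} if, throughout $[t_1,t]$, they lie over $B_{R/2}(x_0)$ while the necks $j_0-1$ and $j_1+1$ stay outside $B_{3R}(x_0)$.

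By \eqref{speed} and \eqref{holder}, each $r_j$ is constant on $[t_1,t]$ up to a factor $1+o(1)$. Fix numbers $b_j=(1+o(1))r_j$, independent of time. \emph{In this subsection we rescale so that $r(t)=1$.} By (B) or \eqref{L2}, at each time there are constants $\bar c_i$ with
\begin{equation}\label{osc}
\|\hat u_i-\bar c_i\|_{L^2(B_{3R}(x_0))}\leq CR.
\end{equation}

Let $\chi=\chi_0^4$, where $\chi_0$ is a standard cutoff that equals $1$ on $B_R(x_0)$ and is supported in $B_{2R}(x_0)$. Let $M'$ be the union of the sheets $j_0,\dots,j_1+1$ over $B_{2R}(x_0)$, and put
\[
E_\chi=\int_{M'}\chi-(j_1-j_0+2)\int_\Sigma\chi,\qquad W_\chi=\int_{M'}\chi H^2,\qquad J=\int_{t_1}^tW_\chi.
\]
Work in normal coordinates at $x_0$. Let $Z_j$ be the field with pole $p_j$ and radius $b_j$, and set $Z_j=0$ for $j$ outside the cluster. On the $i$th sheet put $Y_i=Z_{i-1}-Z_i$. Let $\Omega_i$ be the complement of the balls $B_{2Kr_j}(p_j)$, for $j=i-1,i$. Define $\mathcal D$ by
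\begin{equation}\label{calib}
\sqrt{1+|P|^2}=P\cdot Y+\sqrt{1-|Y|^2}+\mathcal D(P,Y).
\end{equation}
Then $\mathcal D(P,Y)\asymp|P-\tilde Y|^2$ for $|P|,|Y|\leq\frac12$. The \textbf{remainder} of the cluster is
\[
\cR=\sum_jb_j^n\big(\cG(\psi_j)-\cG(0)\big)+\sum_i\int_{\Omega_i}\chi\,\mathcal D(\nabla u_i,Y_i).
\]
Note that $\cR\geq-C$.

\begin{prop}\label{compare}
There is an interaction term $\cI$ such that
\[
\cR(t)+\cI(t)+\tfrac18J\leq\cR(t_1)+\cI(t_1)+CT/R^2+o(1).
\]
It vanishes if the cluster has only one neck. In general, with sums over $j_0\leq j<j_1$,
\[
\cI=\sum2\pi b_jb_{j+1}\log\frac R{d_j}+O(1)\quad(n=2),
\]
\[
c\sum d_j^{2-n}-o(1)\leq\cI\leq C\sum d_j^{2-n}+o(1)\quad(n\geq3).
\]
\end{prop}

\begin{proof}
\emph{Step 1: almost monotonicity.} We have $E_\chi'\leq-\frac12W_\chi+CR^{-2}\int\chi_0^2\vartheta^2$, where the integral is over the annulus $B_{2R}\setminus B_R$. Apply \eqref{cacc} with $\omega$ equal to $\chi_0$ on this annulus and vanishing on $B_{R/2}$. By \eqref{osc}, the integral is at most $C+CR\sqrt{W_\chi}$. Therefore
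\begin{equation}\label{mono}
E_\chi'\leq-\tfrac14W_\chi+CR^{-2}.
\end{equation}

\emph{Step 2: decomposition.} Replace the metric by the Euclidean one. In the original units this changes $E_\chi$ by at most
\[
C(R+g)\Big(r^n+\int_{M'}\vartheta^2\Big)+Cg^2R^n=o(r^n).
\]
For $n=2$ we used Lemma \ref{energy} and $R\leq\ell^{-3}$ here.

Now insert \eqref{calib} on each $\Omega_i$, and integrate $\chi\nabla u_i\cdot Y_i$ by parts. On the two boundary spheres of the $j$th neck, $Z_j$ contributes $-\sigma b_j^{n-1}(\bar u^+-\bar u^-)$. Together with the area of the neck, this gives $b_j^n\cG(\psi_j)+o(1)$. The neighboring fields have zero flux through these spheres, so they contribute $O(d_{j-1}^{1-n}+d_j^{1-n})$.

For $f(Y)=\sqrt{1-|Y|^2}-1$ we have
\[
|f(Z-Z')-f(Z)-f(Z')-Z\cdot Z'|\leq C|Z||Z'|(|Z|^2+|Z'|^2).
\]
For $Z=Z_j$ and $Z'=Z_{j+1}$, the right side has integral $O(d_j^{1-n})$ over $\Omega_{j+1}$. Restoring the removed balls in the cross terms costs the same amount. We conclude that $E_\chi=\cR+\cI+\mathcal B+o(1)$, where
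\[
\cI=\sum_{j_0\leq j<j_1}\Big(\int_{\R^n}\chi Z_j\cdot Z_{j+1}+O(d_j^{1-n})\Big),
\]
\[
\mathcal B=\text{const}+2\sum_j\int_{|x-p_j|>2Kb_j}\chi f(Z_j)-\sum_i\int u_iY_i\cdot\nabla\chi.
\]
For $n\geq3$, $\int\chi Z_j\cdot Z_{j+1}=\frac\sigma{n-2}(b_jb_{j+1})^{n-1}d_j^{2-n}+O(R^{2-n})$. This dominates the $O(d_j^{1-n})$ terms when $D$ is large. For $n=2$ the integral is $2\pi b_jb_{j+1}\log(R/d_j)+O(1)$.

\emph{Step 3: the change of $\mathcal B$.} The integral $\int Y_i\cdot\nabla\chi$ does not depend on the poles. So we may subtract $\bar c_i$ from $u_i$ when we differentiate in $p_j$. Using \eqref{osc} and $|\nabla\chi|\leq C\sqrt\chi/R$, we get
\[
|\mathcal B'|\leq\frac CR\Big(\sum|\dot p_j|+\sqrt{W_\chi}\Big).
\]
By \eqref{speed},
\begin{equation}\label{disp}
\int_{t_1}^t|\dot p_j|\leq C\sqrt{TJ}+o(\sqrt T).
\end{equation}
Hence $|\mathcal B(t)-\mathcal B(t_1)|\leq\frac18J+CT/R^2+o(1)$. Combine this with \eqref{mono}.
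\end{proof}

\subsection{Almost minimal time slices}
We now estimate $\cR$ at times when $W$ is small. We return to the original units, except in the value of $\cR$.

\begin{lem}\label{good2}
Let $n=2$, and suppose that $W\leq g^{2-o(1)}$ at some time. At that time $d\geq g^{o(1)}$, $\psi_j\to0$, and $b_j:=F_j/2\pi=(1+o(1))r_j$. Moreover there are functions $w_i$ with property \textup{(B)} such that:
\begin{enumerate}
\item[(i)] $\|\nabla w_i\|_{L^2}\leq Cr\log\big((\sqrt W+g)/r\big)$;
\item[(ii)] $\|\Delta w_i\|_{L^2(B)}\leq C\|H\|_{L^2(S_i\text{ over }B)}+Cg$ for every ball $B$;
\item[(iii)] if the necks bordering a cluster are at distance $\gg R$ from it, then
\[
\cR\leq Cr^{-2}\sum_i\|\nabla w_i\|^2_{L^2(B_{2R}(x_0))}+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $W\to0$ and $d/r\to\infty$, Schoen's theorem shows that each rescaled neck converges smoothly to a catenoid. So far its axis may be tilted.

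\emph{Step 1: a linear decomposition.} Let $G_j=\chi_*(\rho_j)\log\rho_j$. For a large constant $K'$, let $\Omega_i'$ be the complement of the balls $B_{K'r}(p_j)$, $j=i-1,i$. On $\Omega_i'$ put
\[
\check u_i=u_i-a_i\phi-b_{i-1}G_{i-1}+b_iG_i.
\]
Let $\mathsf m$ be the supremum of $\rho_j|\nabla\check u_i|$ over the annuli $K'r\leq\rho_j\leq2K'r$. Extend $\check u_i$ into the balls with Dirichlet energy at most $C\mathsf m^2$. We claim that for $\varphi\in H^1(\Sigma)$,
\begin{equation}\label{weak}
\Big|\int\nabla\check u_i\cdot\nabla\varphi+\check u_i\varphi-f_i\varphi\Big|\leq C\Big(\||\nabla u_i|^3\|_{L^2(\Omega_i')}+\mathsf m+\frac r{K'^2}+o(r)\Big)\|\varphi\|_{H^1}.
\end{equation}
Here $f_i$ is bounded by $C|H|$ plus a function of $L^2$ norm at most $Cg$, and $C$ is independent of $K'$.

To see this, take the first variation of the graph along $\varphi\pr_y$. Its gradient term is $\nabla u_i+O(|\nabla u_i|^3+g|\nabla u_i|)$. Its zeroth order term is $O(|H|+|u_i|+|\nabla u_i|^2)$. We have $\||\nabla u_i|^2\|_{L^{4/3}}\leq Cg^{3/2}$, and $\Delta G_j$ is bounded away from the pole. This accounts for the interior terms.

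On a boundary circle, the flux densities of the graph and of the logarithmic terms differ by $O\big((\mathsf m+rK'^{-2}+o(r))/K'r\big)$. By \eqref{yeq} and the definition of $b_j$, the integral of this difference is $O(rg^{1/4})$. The oscillation of $\varphi$ on the circle is controlled by $\|\varphi\|_{H^1}$, and its mean by $C\sqrt\ell\|\varphi\|_{H^1}$. This proves \eqref{weak}.

Solve $-\Delta w_i+w_i=f_i$, and put $w_i'=\check u_i-w_i$. Then (ii) holds, and $\|w_i\|_{H^2}\leq C(\sqrt W+g)\leq g^{1-o(1)}$. On $\Omega_i'$,
\[
|\nabla u_i|^3\leq C\Big(h'(K)^2|\nabla w_i'|+|\nabla w_i|^3+g^3+\sum|b_j\nabla G_j|^3\Big).
\]
Take $\varphi=w_i'$ in \eqref{weak}. For $K$ large the first term is absorbed, and we obtain
\begin{equation}\label{wprime}
\|w_i'\|_{H^1}\leq C(\mathsf m+rK'^{-2})+o(r).
\end{equation}

First use \eqref{wprime} with $K'$ fixed. It shows that the gradient of each end of the limit catenoid differs from the corresponding field $\pm Z$ by an $L^2$ function. So the catenoid is vertical, and its radius is $\lim b_j/r$. It follows that $\limsup\mathsf m/r\leq C/K'$. Now let $K'\to\infty$ slowly. Then $\|w_i'\|_{H^1}=o(r)$.

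\emph{Step 2: bounds for $w_i$.} Up to an error of $L^2$ norm $O(K'gr)$, we have $w_i=v_i-b_{i-1}G_{i-1}+b_iG_i-w_i'$. So $w_i$ has property (B). Put $\rho_*=r/(\sqrt W+g)\geq g^{o(1)}$. Mollifying at scale $\rho_*$ changes $w_i$ by $C\rho_*\|w_i\|_{H^2}\leq Cr$ in $L^\infty$ and in $H^1$. Property (B) with $R=\rho_*$ bounds the mollified function. Hence
\begin{equation}\label{wbound}
\|w_i\|_{L^\infty}+\|\nabla w_i\|_{L^2}\leq Cr\log(1/\rho_*)=o(r\ell),
\end{equation}
which includes (i).

\emph{Step 3: separation.} Suppose that $d\leq g^\alpha$ along a sequence, for some fixed $\alpha>0$. Let $j$ be the smallest index for which $d_j/d$ stays bounded. Since $\|\nabla w_i\|_{L^2(B_{Cd})}\leq Cd^{1/2}\|w_i\|_{H^2}=o(r)$, the rescaled gradients $(d/r)\nabla u_j$ and $(d/r)\nabla u_{j+1}$ converge, in $L^2_{loc}$ away from the poles, to fields of the form $-Z$ and $Z-Z'$.

Vary these two sheets along a horizontal field $\chi e$ at scale $d$ around $p_j$. The error terms due to the ambient metric are quadratic in $y$ and $\vartheta$, and total $O(g^2)+o(r^2/d)$. By \eqref{force}, the first variation has size at least $cr^2/d$. But it is at most $C\int|H|\vartheta\leq Cg\sqrt W=o(r^2/d)$. This contradiction proves $d\geq g^{o(1)}$.

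\emph{Step 4: matching.} Average $u_{j+1}-u_j$ over the circle $\rho_j=K'r$. The catenoid gives $O(r\log K')=o(r\ell)$. The decomposition, with \eqref{wbound} and Step 3, gives $g_j\phi(p_j)-2b_j\ell+o(r\ell)$. So $b_j=(1+o(1))r_j$. The limit neck is therefore a translate of $\cC$, and the orthogonality condition forces $\psi_j\to0$.

For (iii), use the smooth convergence inside the balls $B_{K'r}(p_j)$ and the decomposition outside them. The contributions of $a_i\phi$, of the bordering necks, of the choice of coordinates and of $\tilde Y_i-Y_i$ are all $o(1)$.
\end{proof}

When $n\geq3$, a blow-up limit at a neck may contain a chain of several necks at finite distances. We exclude this for minimal limits.

\begin{lem}\label{static}
Let $n\geq3$, and let $D$ be large. Suppose a connected complete minimal hypersurface in $\R^{n+1}$ is a limit of admissible time slices rescaled by $1/r$, and satisfies $\|\hat u_i-\bar c_i\|_{L^q(\R^n)}\leq C$. Then it has only one neck.
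\end{lem}

\begin{proof}
Otherwise there is a sequence of such hypersurfaces, each with at least two necks, in which the least distance $d$ between consecutive necks tends to infinity. The bound \eqref{L2} holds on all balls. So \eqref{cacc} shows that, outside the balls of radius $K'$ around the necks, $\int|\nabla u_i|^2\leq CK'^{-2\kappa}$.

The function $\Delta\hat u_i$ is bounded, and outside the necks $|\Delta\hat u_i|\leq C|\nabla u_i|^2$. It is therefore bounded in $L^1$ and concentrates at the necks. Its mass at a neck tends to plus or minus the flux of that neck. Since $\hat u_i-\bar c_i\in L^q$, this function is the Newtonian potential of $\Delta\hat u_i$.

Choose $j$ as in Step 3 above, and rescale by $1/d$ around $p_j$. Then $d^{n-1}\nabla u_j$ and $d^{n-1}\nabla u_{j+1}$ converge to fields $-Z$ and $Z-Z'$. The convergence holds in $L^1_{loc}$, and by interior estimates it is locally uniform away from the poles. By \eqref{force} the first variation along $\chi e$ is nonzero. This contradicts minimality.
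\end{proof}

\subsection{Stability of the necks}
The following is the key estimate.

\begin{prop}\label{key}
At any admissible time $t$, each neck belongs to a cluster with $R/r\ell^2\to\infty$ and
\[
\cR(t)+\cI(t)\leq o(1).
\]
If $n=2$, then $d(t)\geq g^{o(1)}$ and the cluster has only one neck.
\end{prop}

\begin{proof}
\emph{Small times.} Put $T_0=\ell^{-6k-4}$. Suppose that $n=2$ and $t\leq2T_0$, or that $n\geq3$ and $t/r^2$ is bounded. Take $t_1=0$. Take $R=\ell^{-3}$ if $n=2$, and let $R/r\to\infty$ slowly if $n\geq3$. By \eqref{speed} and \eqref{holder}, each neck is a cluster by itself. The explicit initial data and the inequality $\cG(s\zeta)\leq\cG(0)$ give $\cR(0)\leq o(1)$. Now apply Proposition \ref{compare}. We exclude these times below.

\emph{The case $n=2$, first comparison.} Choose $R_0\in\{\ell^{-3},\ell^{-6},\dots,\ell^{-3k}\}$ so that no $d_j(t)$ lies in $[R_0/\ell,R_0\ell]$. By Lemma \ref{energy} there is $t_0\in[t-2T_0,t-T_0]$ with $W(t_0)\leq Cg^2/T_0$. By \eqref{holder}, the necks move by $o(R_0)$ during $[t_0,t]$. So the maximal chains with $d_j(t)<R_0/\ell$ are clusters of radius $R_0$.

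At time $t_0$, Lemma \ref{good2} gives $\cR\leq C(\log\ell)^2$ and $\cI=o(\ell)$. Proposition \ref{compare} yields $\cI(t)+J/8\leq o(\ell)$. In the original units this says
\begin{equation}\label{tier1}
d(t)\geq g^{o(1)},\qquad\int_{t-T_0}^tW_0\leq o(\ell)r^2,
\end{equation}
where $W_0$ is the quantity $W_\chi$ of the cluster that contains the given neck $j$.

\emph{The case $n=2$, second comparison.} Let $\gamma\to0$ so slowly that $g^\gamma\leq T_0$, $d(t)\geq g^{\gamma/10}$, and the integral in \eqref{tier1} is $o(\gamma\ell)r^2$. The interval $[g^{2\gamma},g^\gamma]$ has mass $\gamma\ell\to\infty$ for the measure $dT/T$. Average with respect to this measure, using \eqref{tier1} and Lemma \ref{energy}. We find $T$ in this interval such that, at $t_1=t-T$,
\[
TW_0(t_1)=o(r^2),\qquad TW(t_1)\leq g^2.
\]
So Lemma \ref{good2} applies at $t_1$. Let $\beta\to\infty$ slowly, with $\beta\leq\ell$. Put $R=\beta\sqrt T$, $R'=\beta R$ and $x_0=p_j(t_1)$. By \eqref{holder}, the necks $j\pm1$ stay at distance $\gg R'$.

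On $B_{R'}(x_0)$, split $w_i$ into a harmonic function and a function with zero boundary values. Property (B) and Lemma \ref{good2}(ii) give
\[
\|\nabla w_i\|_{L^2(B_{2R})}\leq CrR/R'+CR'\big(\sqrt{W_0(t_1)}+g\big)=o(r).
\]
Hence $\cR(t_1)\leq o(1)$ for the cluster consisting of the neck $j$.

We must check that this neck stays over $B_{R/2}(x_0)$. As long as it does, Proposition \ref{compare} and $\cR\geq-C$ give $J\leq C$. Then \eqref{disp} shows that the neck has moved by at most $C\sqrt T=o(R)$. So it never leaves. Proposition \ref{compare} now gives $\cR(t)\leq C\beta^{-2}+o(1)=o(1)$.

\emph{The case $n\geq3$.} Rescale so that $r(t)=1$. Take the maximal chain containing the given neck in which the distances $d_j(t)$ stay bounded. Let $x_0$ be the position of one of its necks at time $t$. Let $T\to\infty$ slowly and put $R'=T^2$. The speeds of the necks are bounded, by \eqref{speed}. So the bordering necks stay at distance $\gg R'$ during $[t-2T,t]$, and the necks of the chain stay over $B_{R'}(x_0)$.

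We first bound the dissipation. Define $E_\chi$ and $W_\chi$ at radius $R'$, using all $k$ sheets. Apply \eqref{cacc} on each $S_i$, with $\omega=\chi_0$ and $c=\bar c_i$. The boundary terms at the waists are bounded. By \eqref{L2}, we get $\int\chi_0^2\vartheta^2\leq C+CR'\sqrt{W_\chi}$. Since $E_\chi=\int\chi(1-|\nu_y|)+O(1)$, it follows that on $[t-2R'^2,t]$
\[
-C\leq E_\chi\leq C+CR'\sqrt{W_\chi},\qquad E_\chi'\leq-\tfrac14W_\chi+CR'^{-2}.
\]
Thus $E_\chi'\leq-cR'^{-2}E_\chi^2$ whenever $E_\chi$ is large. This forces $E_\chi\leq C$ on $[t-R'^2,t]$, and hence $\int_{t-R'^2}^tW_\chi\leq C$.

Choose $t_1\in[t-2T,t-T]$ with $W_\chi(t_1)\leq C/T$, and put $R=T^{1/2+\kappa/4}$. By \eqref{speed}, the necks of the chain move by at most $C\sqrt T$ during $[t_1,t]$. So the chain is a cluster of radius $R$.

At time $t_1$, the limit around each neck of the cluster is minimal. By Lemmas \ref{Lq} and \ref{static} and Schoen's theorem, it is a catenoid whose ends are asymptotic to the heights $\bar c_j$ and $\bar c_{j+1}$. Its radius is therefore $\lim r_j$. Thus $\psi_j(t_1)\to0$ and $d_j(t_1)\to\infty$, so $\cI(t_1)\to0$.

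Take $b_j=r_j(t_1)$. The contribution to $\cR(t_1)$ from the balls of any fixed radius $K'$ around the necks tends to $0$. By \eqref{cacc} and \eqref{L2}, the rest is at most
\[
CK'^{-2\kappa}+CK'^{2-n}+CR^{-2\kappa}+CT^{-1/2}R^{1-\kappa}+o(1).
\]
The terms involving $R$ tend to $0$, and $K'$ is arbitrary. So $\cR(t_1)\leq o(1)$, and Proposition \ref{compare} completes the proof.
\end{proof}

\begin{coro}\label{close}
If $\eta$ and then $g_0$ are small, the inequalities in \textup{(A1)--(A4)} are strict at every admissible time. Moreover, $|\xi|$ is strictly increasing whenever $|\xi|\geq\eta/2$.
\end{coro}

\begin{proof}
Combine Proposition \ref{key} with Lemma \ref{coercive} and $|\xi|\leq\eta$. In units with $r=1$ we obtain
\begin{equation}\label{final}
\|\psi_j\|\leq C_1\eta,\qquad\sum_i\int_{\Omega_i}\chi|\nabla u_i-\tilde Y_i|^2+\cI\leq C\eta^2.
\end{equation}
The constant $C_1$ depends only on $n,k,\delta,\phi$, and not on $K$.

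The bound for $\cI$, or the bound for $d$ when $n=2$, improves (A2). It also shows that the fields of the neighboring necks are small near a given neck. Interpolate \eqref{final} with the higher derivative bounds. This improves the bound on $\psi_j$ in (A1). It also improves the slope and curvature bounds within distance $R/2$ of the neck, because on $\cC$ we have $|A|\leq\sqrt{n(n-1)}<n$, and the slope for $|x|\geq K$ is at most $h'(K)$.

Any other point of a sheet is at distance $\rho\gg r\ell^2$ from the necks of that sheet, in the original units. By \eqref{speed}, the sheet solves \eqref{graph} on a backward parabolic cylinder of radius $c\sqrt{\rho r}$ around this point. The interior estimate gives
\begin{equation}\label{far}
|\nabla u_i|\leq Cg/\sqrt{\rho r}+Cg=o(1).
\end{equation}
If the cylinder reaches $t=0$, we use the explicit initial data as well. By interpolation, $r|A|=o(1)$ at such points. The remaining inequalities were improved in Proposition \ref{slow} and Lemma \ref{height}.

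In the coordinates of the $j$th neck, the metric is Euclidean up to $o(1)$. By \eqref{speed}, $r\dot r_j=o(1)$ and $r|\dot z_j|\leq C\|\psi_j\|_{C^2}+o(1)$. So the flow equation reads
\[
r_j^2\pr_t\psi_j=L\psi_j-r_j\dot z_j\cdot\nu+O(\|\psi_j\|_{C^2}^2)+o(1).
\]
Interpolation gives $\|\psi_j\|_{C^2}\leq C\eta^{3/4}$. Multiply by $\zeta$ and integrate, using $\int\zeta\nu=0$ and Lemma \ref{coercive}. We get
\[
|r_j^2\dot\xi_j-\mu\xi_j|\leq e^{-c_0K}C_1\eta+C\eta^{3/2}+o(1).
\]
The ratios $r_i/r_j$ are bounded independently of $K$. So if $K$ is large and $\eta$ is small, $\sum\xi_j\dot\xi_j>0$ whenever $|\xi|\geq\eta/2$.
\end{proof}

\subsection{Multiplicity \texorpdfstring{$k$}{k} convergence}

\begin{prop}\label{immortal}
For some $s\in\mathcal P$, the flow $M_s(t)$ exists and is admissible for all $t\geq0$.
\end{prop}

\begin{proof}
Write $\|\Theta\|=\max(|\xi|/\eta,|\theta|)$. An admissible flow has bounded curvature on bounded time intervals. So by Corollary \ref{close}, $M_s(t)$ stays smooth and admissible until the first time $T_*(s)$ at which $\|\Theta\|=1$. The set $\{(s,t):t<T_*(s)\}$ is open, and $\Theta_s(t)$ is continuous on it. By Proposition \ref{slow} and Corollary \ref{close}, once $\|\Theta_s\|>\frac12$, the vector $\Theta_s$ does not vanish again before $T_*(s)$.

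Suppose that $T_*(s)<\infty$ for all $s$. For each $s$ choose $t_s<T_*(s)$ with $\|\Theta_s(t_s)\|>\frac12$. The same time works for all parameters near $s$. A partition of unity then gives a continuous function $\tau(s)<T_*(s)$ such that $\|\Theta_s\|>\frac12$ at some time in $[0,\tau(s)]$. Hence $s\mapsto\Theta_s(\tau(s))$ is a continuous map from $\mathcal P$ to $\R^k\setminus\{0\}$.

On $\pr\mathcal P$ we have $\|\Theta_s(0)\|>\frac12$, by \eqref{theta0}. So the restriction of our map to $\pr\mathcal P$ is homotopic in $\R^k\setminus\{0\}$ to $s\mapsto\Theta_s(0)$, and then to the inclusion. The inclusion has degree one, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{sphere}]
Take the flow of Proposition \ref{immortal}. It is connected and embedded, because $M_s(0)$ is.

In case (II), the proof of Proposition \ref{slow} gives $g\asymp e^{-\lambda t}$. In cases (I) and (III), it shows that $\log(e^{\lambda t}g)$ decreases at a rate comparable to $r^{n-1}/g$, on average over unit time. This rate is $1/\log(1/g)$ in case (I), and is comparable to $g^{n-2}$ in case (III). So $g\to0$. Since $\max|A|\asymp1/r$, we also obtain the rates stated after the theorem.

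By (A1), (A3) and Lemma \ref{energy}, $M(t)\to k\Sigma$ as varifolds. By \eqref{far}, the $k$ graphs tend to $0$ in $C^1$ outside the balls $B_{\sqrt g}(p_j)$. In cases (I) and (III), fix $\rho>0$. By \eqref{holder}, interior estimates apply on cylinders of radius $c\rho/\ell$ around points at distance $\rho$ from the necks. They give $|\nabla^mu_i|\leq C_{m,\rho}\,g\ell^m\to0$.

For $S^n\times[-1,1]$, take the two chosen points to be the poles. The initial hypersurfaces are then $SO(n)$-invariant spheres, and the flow keeps this symmetry. The local uniqueness of $z_j$ keeps each $p_j$ at its pole.
\end{proof}

\appendix
\section{Second variation on the catenoid}\label{appA}
We prove Lemma \ref{coercive}. Let $Q(\psi)=\int_\cC|\nabla\psi|^2-|A|^2\psi^2$. We consider $Q$ on the space $\mathcal H$ of functions with $\int_\cC|\nabla\psi|^2+|A|^2\psi^2<\infty$. This space contains the constants. The mean square of $\psi$ on $\{|x|=\rho\}$ is at most $C\log(1+\rho)$ times its squared norm, and $|A|^2=n(n-1)|x|^{-2n}$. So $\int|A|^2\psi^2$ is weakly continuous on $\mathcal H$, and the boundary terms at infinity below vanish.

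Decompose $\psi$ into spherical harmonics. In degree one, the horizontal translations give a Jacobi field with positive profile $|x|^{1-n}$. Hence $Q\geq0$ there, with equality only for these translations. In higher degrees $Q$ is strictly larger. For a radial $\psi$ that vanishes on the waist, $Q(\psi)=\int\nu_y^2|\nabla(\psi/\nu_y)|^2\geq0$. So $Q$ has index one.

The odd radial Jacobi fields are the multiples of $\nu_y$. An even radial element $\psi$ of the kernel satisfies $Q(\psi,|\nu_y|)=0$. This forces $\psi=0$ on the waist, and then $\psi\equiv0$ by uniqueness for ODEs. Thus the kernel of $Q$ is spanned by the components of $\nu$.

Since $Q(\psi,\zeta_0)=-\mu\int\psi\zeta_0$, we conclude that
\begin{equation}\label{pos}
Q(\psi)>0\quad\text{if }\psi\neq0,\ \textstyle\int\psi\zeta_0=0\text{ and }\int\psi\zeta_0\nu=0.
\end{equation}

Each end of $\cC$ has vertical flux $\sigma$, so $0$ is a critical point of $\cG$. Its Hessian is
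\[
Q_K(\psi)=\int_{\cC_{2K}}|\nabla\psi|^2-|A|^2\psi^2-\int_{\pr\cC_{2K}}\psi^2\,\pr_{\mathsf n}\log|\nu_y|,
\]
where $\mathsf n$ is the outward conormal. The boundary term is $O(K^{-n}\log K)\|\psi\|^2$.

We claim that $Q_K(\psi)\geq c\|\psi\|^2-C(\int\psi\zeta)^2$ when $\int\psi\zeta\nu=0$, uniformly for large $K$. If not, there are $K\to\infty$ and functions with $\|\psi\|=1$, $Q_K(\psi)\leq o(1)$ and $\int\psi\zeta\to0$. Then $\int|A|^2\psi^2\geq\frac12-o(1)$. So a weak limit is a nonzero element of $\mathcal H$ that contradicts \eqref{pos}.

The cubic remainder of $\cG$ is at most $C_K\|\psi\|_{C^1}\|\psi\|^2$. This gives the first inequality of the lemma. The second follows from the exponential decay of $\zeta_0$. The last claim holds because $Q_K(\zeta)<0$ for large $K$. \qed

\section{A barrier for moving necks}\label{appB}
We prove Lemma \ref{Lq}, working in the original units. By \eqref{graph} and \eqref{speed},
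\[
\mathsf L\hat u_i:=(\pr_t-\mathsf a\cdot\nabla^2-\mathsf b\cdot\nabla-\mathsf c)\hat u_i=f,
\]
where $|f|\leq C/r$ and $f$ is supported in the balls $B_{2Kr_j}(p_j)$, $j=i-1,i$. Inside these balls we take the coefficients of the heat equation. For $K$ large, $\mathsf a$ is as close to $\gamma_0^{-1}$ as we wish. So $\mathsf L$ has $W^{2,1}_p$ estimates for a fixed $p>n+2$, by perturbation from the heat operator.

Choose $\alpha$ with $1+\frac n{2q}<\alpha<\frac n2$, and then $\beta$ with $4<\beta<2n/\alpha$. Let $\varrho(x,x')$ be a smooth truncation of $\dist(x,x')^2$ that is positive off the diagonal and satisfies $|\nabla_x\varrho|^2\leq4\varrho$. Put
\[
\mathcal K(x,x',\tau)=e^{C'\tau}\tau^{-\alpha}e^{-\varrho/\beta\tau}.
\]
Let $\e'$ bound $|\mathsf a-\gamma_0^{-1}|$. Taking $\tau$ as time, we compute
\[
\frac{\mathsf L\mathcal K}{\mathcal K}\geq C'-C+\Big(\frac{2n-C\e'}\beta-\alpha\Big)\frac1\tau+\Big(1-\frac{4+C\e'}\beta\Big)\frac\varrho{\beta\tau^2}-\frac{C\sqrt\varrho}\tau.
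\]
This is nonnegative for $\tau\leq3\tau_0$, if $\e'$ and $\tau_0$ are small and $C'$ is large.

If $t>\tau_0$, let $t_0=t-\tau_0/2$ and let $U$ solve $\mathsf LU=0$ with $U(t_0)=\hat u_i(t_0)$. Otherwise let $t_0=0$ and $U(0)=\mathring a_i\phi$. Extend $p_j$ as a constant to times before $t_0$, and define
\[
\Phi(x,s)=C''r^{2\alpha-1}\sum_j\int_{t_0-\tau_0}^s\mathcal K\big(x,p_j(s'),r^2+s-s'\big)\,ds',\qquad r=r(t).
\]
For $C''$ large, the term coming from the upper limit of integration gives $\mathsf L\Phi\geq|f|$. By \eqref{init} and $2\alpha<n$, also $\Phi\geq|\hat u_i-U|$ at time $t_0$. The maximum principle gives $|\hat u_i-U|\leq\Phi$ on $[t_0,t]$. Hence
\[
\|\hat u_i-U\|_{L^q(\Sigma)}\leq Cr^{2\alpha-1}\int_{r^2}^\infty\tau^{-\alpha+n/2q}\,d\tau\leq Cr^{1+n/q}.
\]

The $W^{2,1}_p$ estimates show that $U/g$ is uniformly H\"older continuous in space and time near time $t$. By Lemma \ref{height}, $\|U(t)-a_i\phi\|_{L^2}=o(g)$. So $U=\bar c_i+o(g)$ on every parabolic cylinder around $(x_0,t)$ of radius $o(1)$. After rescaling by $1/r$, and letting $R\to\infty$ slowly, we obtain the lemma. \qed

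\end{document}
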